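\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}
\newtheorem{hyp}{Assumption}
\renewcommand{\thehyp}{\Alph{hyp}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

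\begin{document}

\title{On the global well-posedness of mean curvature flow with nonlocal forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study mean curvature flow with a forcing that depends on the evolving set in a nonlocal and non-monotone way, for instance through its volume. Such flows have no comparison principle, and uniqueness has been known for short times or under geometric conditions that exclude singularities. We prove that, in every dimension and for every bounded Lipschitz initial set, the flow is well-posed for all time, through all singularities, once a generic continuous function of time alone is added to the velocity. The same holds for almost every path of a continuous Gaussian process and, for $C^2$ initial sets, of white noise. The comparison principle is replaced by a covering lemma for one-parameter families of solutions that are ordered only when they are close to each other.
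\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. We study bounded sets $(\Omega_t)_{t\geq0}$ in $\R^n$ whose boundaries evolve according to
\begin{equation}\label{main}
V=-H+\lambda[\Omega_t](x,t)+f(t).
\end{equation}
In this law $V$ is the outward normal speed, $H$ is the sum of the principal curvatures, positive for balls, and $f$ is a given function of time alone. The forcing $\lambda$ may depend on the whole set, and no monotonicity is assumed. One example is the volume-dependent forcing $\lambda_0(|\Omega_t|)$ studied by Kim and Kwon \cite{KK}. Another is $c_0*\one_{\Omega_t}+c_1$ with a kernel $c_0$ of variable sign, which models dislocations with line tension \cite{BLM}.

\medskip

The basic question is whether \eqref{main} determines the evolution after singularities have formed. When $\lambda$ does not depend on the set, uniqueness can fail because the front fattens. The comparison principle shows that this is exceptional: among strictly nested initial sets, only countably many can fatten. When $\lambda$ does depend on the set, nested sets need not stay nested, and this argument is lost. Accordingly, uniqueness for \eqref{main} has been proved for a short time \cite{BLM}, and for all time when the initial set is close enough to a ball that no singularity occurs \cite{KK}.

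\medskip

We show that non-uniqueness remains exceptional for \eqref{main}. No restriction is placed on the shape or topology of the set, on the singularities, or on the sign or size of the coupling. The only thing we perturb is the scalar function $f$.

Write $\cX:=\{\chi\in L^1(\R^n):0\le\chi\le1\}$, and identify sets with their indicator functions.

\begin{hyp}\label{hypA}
There are $\Lambda,L>0$ such that, for all $\chi,\tilde\chi\in\cX$, $x,y\in\R^n$ and $t\ge0$,
\[
|\lambda[\chi](x,t)|\le\Lambda,\qquad
|\lambda[\chi](x,t)-\lambda[\tilde\chi](y,t)|\le\Lambda|x-y|+L\|\chi-\tilde\chi\|_{L^1}.
\]
Moreover $t\mapsto\lambda[\chi](\cdot,t)$ is continuous in the uniform norm.
\end{hyp}

This covers bounded Lipschitz functions $\lambda_0$ of the volume, and kernels $c_0\in W^{1,1}\cap L^\infty$. The unbounded and singular functions $\lambda_0$ allowed in \cite{KK} are treated by truncation in Corollary~\ref{cor:volume}.

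\begin{hyp}\label{hypB}
$\Omega_0$ is a bounded open set with Lipschitz boundary.
\end{hyp}

We call \eqref{main} \emph{well-posed} on $[0,T]$ if it has exactly one weak solution there, the front of this solution has measure zero at almost every time, and weak solutions with nearby data converge to it (Definition~\ref{def:weak}). It is \emph{globally well-posed} if this holds for every $T$. Assumption~\ref{hypA} is in force throughout.

\begin{THM}{\rm[Generic well-posedness, Theorem~\ref{thm:generic}]}\label{T1}
Let $\Omega_0$ satisfy Assumption~\ref{hypB}. Then \eqref{main} is globally well-posed for all $f$ in a dense $G_\delta$ subset of $C([0,\infty))$.
\end{THM}

The conclusion cannot hold for every $f$, even for smooth planar data and constant $\lambda$ \cite{BP}. We deduce Theorem~\ref{T1} from a measure-theoretic statement. Let $W$ be a standard one-dimensional Brownian motion.

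\begin{THM}{\rm[Almost sure well-posedness, Theorem~\ref{thm:as}]}\label{T2}
Let $f_0$ be continuous and $\e>0$. In each of the following cases, \eqref{main} is globally well-posed with probability one.
\begin{itemize}
\item[(a)] $\Omega_0$ satisfies Assumption~\ref{hypB}, and $f(t)=f_0(t)+\e\int_0^t(t-s)^{\alpha-1/2}dW_s$ with $0<\alpha<\frac12$.
\item[(b)] $\Omega_0$ is bounded with $C^2$ boundary, and $f=f_0+\e\dot W$.
\end{itemize}
\end{THM}

In case (a) the function $f$ is continuous. In both cases uniqueness holds path by path: competing solutions are not required to be adapted to the noise. Our last result concerns the law without any perturbation. It extends the classical fact that almost no level set fattens, which is the limit $L\to0$.

\begin{THM}{\rm[Unperturbed flow, Theorem~\ref{thm:levels}]}\label{T3}
Let $f=0$ and let $\Omega_0\subset B_{R_0}$ be open and nonempty. Consider the flows starting from the $a$-neighborhoods of $\Omega_0$, for $0<a\le1$. They are well-posed on $[0,T]$ for all $a$ outside a set of measure at most $400\,LTe^{\Lambda T}|B_{R_0+1+\Lambda T}|$.
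\end{THM}

The proofs rest on a conditional form of comparison. Suppose that two solutions are pushed outward by different amounts $a<b$. They may well cross, because they feel different forcings. However, they are ordered if their distance in a suitable weighted $L^1$ norm is less than $b-a$. We show that this alone bounds the measure of the parameters $a$ at which uniqueness fails (Lemma~\ref{lem:cover}). Over a time interval of length $\theta$, the feedback can separate two fronts by an amount of order $\theta^{3/2}$, whereas the noise in (a) moves them by an amount of order $\theta^{1+\alpha}$. Uniqueness is therefore unlikely to be lost in the next short interval, whatever the present shape may be. Since Brownian martingales are continuous, it is never lost.

\medskip

The method has limits. It gives perturbations that are H\"older continuous of any order below $\frac12$, but not smooth ones. It does not give global uniqueness for generic initial sets when $f=0$. It applies to every penalization $\lambda_0(v)=(m-v)/\delta$ of a volume constraint, but not to the exact constraint.

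\bigskip

\noindent{\bf Literature}

\medskip

The level set method for local flows is due to Evans and Spruck \cite{ES1} and Chen, Giga and Goto \cite{CGG}; see \cite{BSS} for fattening and \cite{Giga} for a general account. Weak solutions of non-monotone problems were introduced in \cite{GGI,SS}, and their global existence was proved in wide generality in \cite{BCLM}.

Without the curvature term, global uniqueness is known when the velocity has a sign \cite{ACM}. With curvature, the closest results are those of Barles, Ley and Mitake \cite{BLM} and Kim and Kwon \cite{KK}. The first gives short-time uniqueness from Lipschitz data for a large class of laws, by way of a lower gradient bound that cannot persist in general. The second gives global well-posedness for volume-dependent forcing when $\Omega_0$ has the $\rho$-reflection property. For the volume-preserving flow, see \cite{MSS} for global weak solutions and \cite{Laux} for uniqueness while a smooth solution exists. We know of no published uniqueness theorem for \eqref{main} that passes through arbitrary singularities.

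Noise as a remedy for fattening was studied, for particular planar configurations and local laws, by Dirr, Luckhaus and Novaga \cite{DLN} and Souganidis and Yip \cite{SY}. Level set flows driven by continuous paths are due to Lions and Souganidis; see \cite{LS}. The difficulty addressed here is the feedback. Since $\lambda$ varies in space and the noise does not, the feedback cannot be removed by a Girsanov transformation. Our covering lemma adapts the proof of the weak-type bound for the maximal function. Maximal functions were used for a related purpose in ordinary differential equations by Crippa and De Lellis \cite{CDL}, and the notion of path-by-path uniqueness goes back to Davie \cite{Davie}.

\bigskip

\noindent{\bf Outline of the paper}

\medskip

Section~\ref{sec:visc} defines weak solutions, together with a larger compact class in which uniqueness will be proved. Section~\ref{sec:geom} establishes the conditional comparison. Section~\ref{sec:uniq} contains the covering lemma and Theorem~\ref{T3}. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{sec:wp}. An estimate on the volume swept by the front is deferred to the appendix.

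\section{Viscosity Solutions}\label{sec:visc}

We begin with some notation.

\medskip

\noindent$\bullet$ For a continuous function $u(x,t)$ we write $u(t):=u(\cdot,t)$ and
\[
\Omega_t(u):=\{u(t)>0\},\qquad K_t(u):=\{u(t)\ge0\},\qquad \Gamma_t(u):=\{u(t)=0\}.
\]

\noindent$\bullet$ For $g:\R^n\to\R$ continuous and $r\ge0$, we set $g^{\oplus r}(x):=\max_{|y-x|\le r}g(y)$.

\noindent$\bullet$ $\cP$ is the space of continuous paths $w:[0,\infty)\to\R$ with $w(0)=0$, with locally uniform convergence. In \eqref{main} we write $f=w'$, and we allow any $w\in\cP$.

\noindent$\bullet$ $\cA$ is the set of strongly measurable maps $t\mapsto c(t)\in C_b(\R^n)$ with $\|c(t)\|_\infty\le\Lambda$ and $\Lip c(t)\le\Lambda$.

\subsection{Prescribed forcing}
Consider the level set equation
\begin{equation}\label{level}
u_t=|Du|\Big(\Div\frac{Du}{|Du|}+c(x,t)+w'(t)\Big).
\end{equation}
Suppose first that $c\in\cA$ is continuous in $t$ and that $w\in C^1$. We use the following standard facts \cite{CGG,GGIS,Giga}. Bounded uniformly continuous viscosity sub- and supersolutions satisfy the comparison principle. For every Lipschitz function $g$ that is constant outside a ball, there is a unique such solution with $u(s)=g$. We denote it by $U_s[c,w]g$, and we put $U:=U_0$. Composition with a nondecreasing Lipschitz function $\phi$ preserves sub- and supersolutions, so that $U_s[c,w](\phi\circ g)=\phi\circ U_s[c,w]g$.

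The next lemma is the familiar sup-convolution argument, used for instance in \cite[Section 2]{KK}.

\begin{lem}\label{lem:conv}
Let $u=U_s[c,w]g$ and $\tu=U_s[\tilde c,\tilde w]\tilde g$. Let $r\ge0$, let $\ell$ be integrable with $\ell(t)\ge\|c(t)-\tilde c(t)\|_\infty$, and set
\begin{equation}\label{rho}
\rho(t):=e^{-\Lambda(t-s)}r+\int_s^te^{-\Lambda(t-t')}\big(d(\tilde w-w)(t')-\ell(t')\,dt'\big).
\end{equation}
If $\rho\ge0$ on $[s,T]$ and $g^{\oplus r}\le\tilde g$, then $u(t)^{\oplus\rho(t)}\le\tu(t)$ for $s\le t\le T$.
\end{lem}

\begin{proof}
Decreasing $\ell$ increases $\rho$, so we may take $\ell=\|c-\tilde c\|_\infty$. Then $\rho\in C^1$ and $\rho'=\tilde w'-w'-\Lambda\rho-\ell$. It suffices to show that $\hat u(t):=u(t)^{\oplus\rho(t)}$ is a subsolution for $(\tilde c,\tilde w)$.

Let $\varphi$ touch $\hat u$ from above at $(x_0,t_0)$. Choose $y_0=x_0+\rho(t_0)q$ with $|q|\le1$ and $\hat u(x_0,t_0)=u(y_0,t_0)$. If $\rho(t_0)>0$, then $x_0$ is a local minimum point of $\varphi(\cdot,t_0)$ on $\overline B_{\rho(t_0)}(y_0)$, and therefore $q\cdot D\varphi=|D\varphi|$ at $(x_0,t_0)$. If $\rho(t_0)=0$, we may choose $q$ with this property.

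The function $\varphi(y-\rho(t)q,t)$ touches $u$ from above at $(y_0,t_0)$. Hence $\varphi$ satisfies the subsolution inequality at $(x_0,t_0)$ with forcing
\[
c(y_0,t_0)+w'+\rho'\le\tilde c(x_0,t_0)+\ell+\Lambda\rho+w'+\rho'=\tilde c(x_0,t_0)+\tilde w'.\qedhere
\]
\end{proof}

Choose $r$ so large that $\rho\ge0$, and compare the initial data $g$ and $g+r\Lip g$. This gives
\begin{equation}\label{cont}
\sup_{\R^n\times[s,T]}|u-\tu|\le\|g-\tilde g\|_\infty+e^{\Lambda T}\Lip(g)\Big(2\osc_{[s,T]}(w-\tilde w)+\int_s^T\|c-\tilde c\|_\infty\,dt\Big).
\end{equation}
Thus $U_s[c,w]g$ extends by continuity to all $c\in\cA$ and $w\in\cP$. For $c=0$ this is the pathwise solution of \cite{LS}. The semigroup property, the identity for $\phi\circ g$ and \eqref{cont} pass to the limit. So does Lemma~\ref{lem:conv}, with the integral in \eqref{rho} understood by parts: in the approximation one replaces $r$ by $r+\delta$ and $\tilde g$ by $\tilde g+\delta\Lip g$, and then lets $\delta\to0$.

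By an \emph{initial function} we mean a $1$-Lipschitz function $g$ with $|g|\le1$ and $g\le\max\{R_0-|x|,-1\}$ for some $R_0$. For $u=U[c,w]g$, comparison with planar fronts gives
\begin{equation}\label{support}
u(x,t)\le\max\{R_0+\Lambda t+w(t)-|x|,-1\}.
\end{equation}
By Lemma~\ref{lem:conv}, $u(t)$ is $e^{\Lambda t}$-Lipschitz. The unforced solution $U_s[0,0]u(s)$ moves by at most $C\sqrt{t-s}$ in the uniform norm, so \eqref{cont} gives a modulus of continuity for $u$ in time that does not depend on $c$. Consequently
\begin{equation}\label{compact}
\{U[c,w]g:c\in\cA\}\ \text{ is precompact for uniform convergence on }\R^n\times[0,T].
\end{equation}

\subsection{Nonlocal forcing}
Let $d_0$ be the signed distance to $\partial\Omega_0$, positive inside. The initial function associated with $\Omega_0$ is $g_0:=\max\{-1,\min\{1,d_0\}\}$. The following notion of solution is that of \cite{GGI,SS,BCLM}.

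\begin{DEF}\label{def:weak}
A \emph{weak solution} of \eqref{main} on $[0,T]$ with data $(g,w)$ is a pair $(u,\chi)$, with $\chi:[0,T]\to\cX$ measurable, such that
\[
u=U[c,w]g\ \text{ for }c(t)=\lambda[\chi(t)](\cdot,t),\qquad \one_{\Omega_t(u)}\le\chi(t)\le\one_{K_t(u)}\ \text{ for a.e. }t.
\]
The problem is \emph{well-posed} on $[0,T]$ if the following hold.
\begin{itemize}
\item[(i)] There is exactly one weak solution $(u,\chi)$, up to null sets for $\chi$.
\item[(ii)] $|\Gamma_t(u)|=0$ for a.e.\ $t$.
\item[(iii)] If $(u_j,\chi_j)$ are weak solutions with data $(g_j,w_j)\to(g,w)$ uniformly, then $u_j\to u$ uniformly and $\chi_j\to\chi$ in $L^1(\R^n\times(0,T))$.
\end{itemize}
\end{DEF}

It is convenient to work in a larger class, which is always nonempty and compact.

\begin{DEF}
For $c\in\cA$ define the defect
\[
\cE(c,u):=\int_0^T\Big(\big\|c(t)-\lambda[\Omega_t(u)](\cdot,t)\big\|_\infty-L|\Gamma_t(u)|\Big)_+dt.
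\]
A function $u$ is a \emph{limit solution}, written $u\in\cS_T(g,w)$, if there are $c_k\in\cA$ such that $U[c_k,w]g\to u$ uniformly on $\R^n\times[0,T]$ and $\cE(c_k,u)\to0$.
\end{DEF}

If $(u,\chi)$ is a weak solution, then $\cE(\lambda[\chi],u)=0$, so $u$ is a limit solution. Limit solutions satisfy \eqref{support}, and their restrictions to shorter intervals are limit solutions.

\begin{lem}\label{lem:limit}
\begin{itemize}
\item[(a)] $\cS_T(g,w)$ is nonempty. Each of its elements extends to an element of $\cS_{T'}(g,w)$, for any $T'>T$.
\item[(b)] If $(g_j,w_j)\to(g,w)$ uniformly and $u_j\in\cS_T(g_j,w_j)$, then a subsequence of $u_j$ converges uniformly to an element of $\cS_T(g,w)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $c_k$ be as in the definition on $[0,T]$. For $t>T$ define $c_k$ and $u_k=U[c_k,w]g$ on successive intervals of length $1/k$ by
\[
c_k(t):=\lambda[\Omega_{(t-1/k)_+}(u_k)](\cdot,t).
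\]
By \eqref{compact}, a subsequence of $u_k$ converges uniformly on $[0,T']$ to some $u$. Then
\[
\limsup_k|\Omega_{(t-1/k)_+}(u_k)\triangle\Omega_t(u)|\le|\Gamma_t(u)|,
\]
so the defect on $[0,T']$ tends to zero. The same construction with $T=0$ gives existence.

(b) Choose $c_j$ with $\|U[c_j,w_j]g_j-u_j\|_\infty+\cE(c_j,u_j)\le1/j$. By \eqref{cont} and \eqref{compact}, along a subsequence $u_j$ and $U[c_j,w]g$ have a common uniform limit $u$. In particular the sets $K_t(u_j)$ lie in a fixed ball for large $j$. By Assumption~\ref{hypA},
\[
\cE(c_j,u)\le\cE(c_j,u_j)+L\int_0^T\big(|\Omega_t(u_j)\triangle\Omega_t(u)|+|\Gamma_t(u_j)|-|\Gamma_t(u)|\big)_+dt.
\]
The function $\one_{\Omega_t(u_j)\triangle\Omega_t(u)}+\one_{\Gamma_t(u_j)}$ is at most $1$ on $\Gamma_t(u)$, and it tends to $0$ pointwise elsewhere. Hence $\cE(c_j,u)\to0$.
\end{proof}

We measure non-uniqueness and fattening together, by means of
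\[
N_t(u,\tu):=\big(K_t(u)\cup K_t(\tu)\big)\setminus\big(\Omega_t(u)\cap\Omega_t(\tu)\big),\qquad
\cD_T(g,w):=\sup_{u,\tu\in\cS_T(g,w)}\int_0^T|N_t(u,\tu)|\,dt.
\]
Note that $N_t(u,u)=\Gamma_t(u)$.

\begin{lem}\label{lem:D}
$\cD_T(g,w)$ is nondecreasing in $T$, is upper semicontinuous in $(g,w)$, and depends on $w$ only through $w|_{[0,T]}$. If $\cD_T(g,w)=0$, then $\cS_T(g,w)$ has one element and \eqref{main} is well-posed on $[0,T]$.
\end{lem}

\begin{proof}
Monotonicity follows from Lemma~\ref{lem:limit}(a). Semicontinuity follows from Lemma~\ref{lem:limit}(b), because $\int|N_t|\,dt$ is upper semicontinuous under uniform convergence.

Let $\cD_T=0$ and $u\in\cS_T(g,w)$. Then $|\Gamma_t(u)|=0$ for a.e.\ $t$, so $c_k\to c:=\lambda[\Omega_t(u)]$ in $L^1(0,T;C_b)$. By \eqref{cont}, $u=U[c,w]g$, and $(u,\one_{\{u>0\}})$ is a weak solution. All limit solutions have the same positivity set up to a null set. They therefore have the same $c$, and they coincide. Property (iii) follows from Lemma~\ref{lem:limit}(b) and (ii).
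\end{proof}

When $g=g_0$ we omit $g$ from the notation. The first time at which well-posedness may be lost is
\begin{equation}\label{sigma}
\sigma(w):=\inf\{T>0:\cD_T(w)>0\}\in[0,\infty].
\end{equation}
If $\cD_T(w)>0$, then $\cD_{T'}(w)>0$ for some $T'<T$. Thus $\sigma(w)<T$ if and only if $\cD_T(w)>0$.

\section{Geometry of the Flow}\label{sec:geom}

In this section we show that two solutions driven by different paths are ordered, provided that they are close compared with the difference of the paths.

\subsection{Comparison and continuity in time}

\begin{lem}\label{lem:comp}
Let $u\in\cS_T(g,w)$ and $\tu\in\cS_T(\tilde g,\tilde w)$, and let $s\in[0,T)$, $r\ge0$. Define $\rho$ by \eqref{rho} with $\ell(t)=2L|N_t(u,\tu)|$, and assume that $\rho\ge0$ on $[s,T]$. Then the following hold for $s\le t\le T$.
\begin{itemize}
\item[(a)] If $u(s)^{\oplus r}\le\tu(s)$, then $u(t)^{\oplus\rho(t)}\le\tu(t)$.
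\item[(b)] If $K_s(u)+\overline B_r\subset\Omega_s(\tu)$, then $K_t(u)\subset\Omega_t(\tu)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $c_k$ and $\tilde c_k$ be approximating fields for $u$ and $\tu$. We have
\[
|\Gamma_t(u)|+|\Gamma_t(\tu)|+|\Omega_t(u)\triangle\Omega_t(\tu)|\le2|N_t(u,\tu)|.
\]
Hence $\|c_k-\tilde c_k\|_\infty\le\ell+\e_k$ for some functions $\e_k\ge0$ with $\delta_k:=e^{\Lambda T}\int_0^T\e_k\to0$.

Let $\phi$ be nondecreasing and Lipschitz, with $(\phi\circ u(s))^{\oplus r}\le\tu(s)$. By the semigroup property and \eqref{cont},
\[
U_s[c_k,w](\phi\circ u(s))\to\phi\circ u,\qquad U_s[\tilde c_k,\tilde w]\tu(s)\to\tu.
\]
Apply Lemma~\ref{lem:conv} with $\ell+\e_k$, $r+\delta_k$ and $\tu(s)+\delta_k\Lip(\phi\circ u(s))$ in place of $\ell$, $r$ and $\tilde g$. The resulting radius is at least $\rho$. Letting $k\to\infty$, we obtain $(\phi\circ u(t))^{\oplus\rho(t)}\le\tu(t)$.

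Part (a) is the case $\phi(z)=z$. In (b), compactness gives $\eta\in(0,1)$ such that $\tu(s)\ge\eta$ on $\{u(s)\ge-\eta\}+\overline B_r$. Take $\phi=-1$ on $(-\infty,-\eta]$, $\phi=\eta$ on $[0,\infty)$, and $\phi$ linear in between.
\end{proof}

The following estimate is proved in the appendix.

\begin{lem}\label{lem:holder}
Let $\Omega_0$ satisfy Assumption~\ref{hypB}, and let $w\in C^1$ with $|w'|\le R$ on $[0,T]$. There is $C=C(\Omega_0,\Lambda,R,T)$ such that every $u\in\cS_T(w)$ satisfies
\[
|\Omega_t(u)\triangle\Omega_s(u)|+|K_t(u)\triangle K_s(u)|\le C|t-s|^{1/2}\qquad\text{for }s,t\in[0,T].
\]
\end{lem}

We also need the following consequence of the lower gradient bound of Barles, Ley and Mitake.

\begin{thm}{\rm\cite[Section 3]{BLM}}\label{thm:BLM}
Let $\Omega_0$ satisfy Assumption~\ref{hypB}, let $c\in\cA$ be continuous in $t$, and let $w\in C^1$. Then $\Gamma_t(U[c,w]g_0)$ has empty interior for all sufficiently small $t$.
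\end{thm}

\subsection{Ordering in one-parameter families}\label{sec:family}
We treat two cases in parallel.

\medskip

\noindent$\bullet$ \emph{Regular case.} $\Omega_0$ satisfies Assumption~\ref{hypB} and the paths are $C^1$. We set $\kappa:=\frac12$ and $\|w\|_T:=\max_{[0,T]}|w'|$.

\noindent$\bullet$ \emph{Rough case.} $\Omega_0$ is bounded with $C^2$ boundary and the paths are continuous. We set $\kappa:=0$ and $\|w\|_T:=\max_{[0,T]}|w|$.

\medskip

Fix $T,R,h_0>0$, $\tau\in[0,T]$, $\theta\in(0,1]$, and an exponent $p$ with $2\kappa<p<1+\kappa$. Put $h(t):=h_0(t-\tau)_+^p$. Let $I$ be an interval, and let $(w^a)_{a\in I}$ be paths such that
\begin{gather}
w^b-w^a=(b-a)h\ \text{ on }[0,\tau+\theta],\qquad\|w^a\|_{\tau+\theta}\le R,\label{fam1}\\
\text{either }\tau=0,\ \text{ or }\ \sigma(w^a)>\tau\text{ for a dense set of }a\in I.\label{fam2}
\end{gather}
The constants $C$ below are independent of $\tau$, $\theta$, $h_0$ and the family.

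\begin{prop}\label{prop:order}
Let $a,b\in I$, $u\in\cS_{\tau+\theta}(w^a)$ and $\tu\in\cS_{\tau+\theta}(w^b)$. For $\tau<t\le\tau+\theta$ we have
\begin{equation}\label{Nbound}
|N_t(u,\tu)|\le C(t-\tau)^\kappa.
\end{equation}
Moreover, if
\begin{equation}\label{close}
b-a>2Le^{\Lambda}\int_\tau^{\tau+\theta}\frac{|N_t(u,\tu)|}{h(t)}\,dt,
\end{equation}
then $K_t(u)\subset\Omega_t(\tu)$ for $\tau<t\le\tau+\theta$.
\end{prop}

\begin{proof}
1. All the paths agree on $[0,\tau]$. If $\tau>0$, then \eqref{fam2} gives $\cD_\tau(w^a)=0$ for every $a$. In all cases $u(\tau)=\tu(\tau)$.

In the rough case \eqref{Nbound} follows from \eqref{support}. In the regular case $|\Gamma_\tau(u)|=0$. This is clear for $\tau=0$. For $\tau>0$ it holds because $|\Gamma_t(u)|$ is continuous by Lemma~\ref{lem:holder} and vanishes a.e.\ in $(0,\tau)$. Now \eqref{Nbound} follows from Lemma~\ref{lem:holder}.

\medskip

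2. Let $a<b$ and define
\[
P(t):=\int_\tau^te^{\Lambda(t'-\tau)}\big((b-a)h'(t')-2L|N_{t'}(u,\tu)|\big)\,dt'.
\]
Since $p-1<\kappa$, \eqref{Nbound} shows that the integrand is positive near $\tau$. So $P$ is strictly increasing on an initial interval. Lemma~\ref{lem:comp}(a), with $s=\tau$ and $r=0$, then shows that for every $s>\tau$ close enough to $\tau$
\begin{equation}\label{short}
u(s)^{\oplus m}\le\tu(s)\quad\text{for some }m=m(s)>0.
\end{equation}
This step does not use \eqref{close}, so it applies to any two solutions with distinct parameters.

\medskip

3. We claim that, if $a<b$, there are times $s>\tau$ arbitrarily close to $\tau$ such that
\begin{equation}\label{strict}
K_s(u)\subset\Omega_s(\tu).
\end{equation}

Suppose first that $\tau>0$. Choose $a_*\in(a,b)$ with $\sigma(w^{a_*})>\tau$, and $u_*\in\cS_{\tau+\theta}(w^{a_*})$. For a.e.\ $s>\tau$ close to $\tau$, the set $\Gamma_s(u_*)$ has empty interior, and \eqref{short} gives $m>0$ with
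\begin{equation}\label{sandwich}
u(s)^{\oplus m}\le u_*(s),\qquad u_*(s)^{\oplus m}\le\tu(s).
\end{equation}
Let $x\in K_s(u)$. By the first inequality $B_m(x)\subset K_s(u_*)$, so $B_m(x)$ contains a point of $\Omega_s(u_*)$. By the second inequality $x\in\Omega_s(\tu)$.

Next let $\tau=0$, in the regular case. Take any $a_*\in(a,b)$, and set $c_*:=\lambda[\Omega_0]$ and $u_*:=U[c_*,w^{a_*}]g_0$. By Lemma~\ref{lem:holder}, the approximating fields of $u$ and $\tu$ differ from $c_*$ by at most $Ct^{1/2}$, up to errors that tend to zero in $L^1(0,\theta)$. The proofs of Lemma~\ref{lem:comp}(a) and step 2, with $\ell=Ct^{1/2}$, give \eqref{sandwich} for small $s$. By Theorem~\ref{thm:BLM}, $\Gamma_s(u_*)$ has empty interior, and we conclude as before.

Finally let $\tau=0$, in the rough case. Let $\Omega_0$ have interior and exterior tangent balls of radius $r_0\le1$, and set $C_0:=\Lambda+2(n-1)/r_0$. Let $c\in\cA$ be continuous, $w\in C^1$ and $d_0(z)\ge r_0$. The function $r_0-|x-z|+w(t)-C_0t$, truncated at the levels $-1$ and $r_0/4$, lies below $g_0$ at $t=0$. It is a subsolution of \eqref{level} as long as $|w(t)|+C_0t<r_0/4$, because it is constant where $|x-z|<r_0/2$. Optimizing in $z$, and arguing symmetrically with exterior balls, we get on this time interval
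\[
\min\{d_0+w(t)-C_0t,\ r_0/4\}\le (U[c,w]g_0)(t)\le\max\{d_0+w(t)+C_0t,\ -r_0/4\}.
\]
These bounds pass to limit solutions. They imply \eqref{strict} for small $s$ with $(b-a)h(s)>2C_0s$, and this inequality holds for all small $s$ because $p<1$.

\medskip

4. Assume \eqref{close}. Since $h$ is increasing and $\theta\le1$,
\[
P(t)\ge h(t)\Big(b-a-2Le^\Lambda\int_\tau^t\frac{|N_{t'}(u,\tu)|}{h(t')}\,dt'\Big)>0\qquad\text{for }\tau<t\le\tau+\theta.
\]
As $P(\tau)=0$ and $P$ is increasing near $\tau$, we have $P\ge P(s)$ on $[s,\tau+\theta]$ whenever $s$ is close enough to $\tau$. Choose such an $s$ satisfying \eqref{strict}. Lemma~\ref{lem:comp}(b) applies with $r=0$, since $\rho(t)=e^{-\Lambda(t-\tau)}(P(t)-P(s))\ge0$. It gives $K_t(u)\subset\Omega_t(\tu)$ on $[s,\tau+\theta]$. We conclude by letting $s\downarrow\tau$.
\end{proof}

\section{Uniqueness of the Flow}\label{sec:uniq}

Proposition~\ref{prop:order} says nothing about two solutions with the same parameter, or about solutions that are far apart. We now show that it nevertheless forces uniqueness for most parameters.

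\subsection{A covering lemma}

\begin{lem}\label{lem:cover}
Let $(Q,\mu)$ be a measure space and $I\subset\R$ an interval. For each $a\in I$ let $S_a$ be a nonempty collection of pairs $x=(O_x,K_x)$ of measurable sets with $O_x\subset K_x$. Put
\[
d(x,y):=\mu\big((K_x\cup K_y)\setminus(O_x\cap O_y)\big).
\]
Assume that, for all $a,b\in I$, $x\in S_a$ and $y\in S_b$,
\begin{itemize}
\item[(i)] $d(x,y)\le D$;
\item[(ii)] if $b-a>d(x,y)$, then $K_x\subset O_y$.
\end{itemize}
Then the set $E:=\{a\in I: d(x,y)>0\text{ for some }x,y\in S_a\}$ has outer Lebesgue measure at most $200D$.
\end{lem}

\begin{proof}
1. Let $m(a,r)$ be the supremum of $d(x,y)$ over all $x$ and $y$ with parameters in $I\cap[a-r,a+r]$. It is nondecreasing in $r$. For $a\in E$ set
\[
r_a:=\sup\{r>0:m(a,r)>r/3\}\in(0,3D].
\]
Then
\begin{equation}\label{max}
m(a,r_a)\ge r_a/3,\qquad m(a,r)\le r/3\ \text{ for all }r>r_a.
\end{equation}
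Remove from $E$ the points within distance $6D$ of an endpoint of $I$, which form a set of measure at most $12D$. For the remaining points, $a\pm2r_a\in I$.

\medskip

2. For such a point $a$, choose $x_a^\pm\in S_{a\pm2r_a}$. Choose also $x,y$ with parameters in $[a-r_a,a+r_a]$ and $d(x,y)\ge r_a/4$. The parameters of $x_a^\pm$ differ from those of $x$ and $y$ by at least $r_a$, while the corresponding distances are at most $m(a,2r_a)\le2r_a/3$. By (ii),
\[
K_{x_a^-}\subset O_x\cap O_y\subset K_x\cup K_y\subset O_{x_a^+}.
\]
Hence the layer $A_a:=O_{x_a^+}\setminus K_{x_a^-}$ satisfies $\mu(A_a)\ge r_a/4$.

\medskip

3. By Vitali's covering lemma there are countably many of these points $a_i$, with radii $r_i:=r_{a_i}$, such that the intervals $[a_i-4r_i,a_i+4r_i]$ are disjoint and their fivefold enlargements cover all the remaining points of $E$.

Let $a_i<a_j$ and $r:=a_j-a_i>4(r_i+r_j)$. The parameters $a_i+2r_i$ and $a_j-2r_j$ lie in $[a_i,a_i+r]$. They differ by more than $r/2$, while $m(a_i,r)\le r/3$ by \eqref{max}. By (ii),
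\[
K_{x_{a_i}^+}\subset O_{x_{a_j}^-}.
\]
Thus the layers $A_{a_i}$ are pairwise disjoint. A finite union of them is contained in $O_{x^+_{a''}}\setminus K_{x^-_{a'}}$, where $a'$ and $a''$ are the smallest and largest of the points involved. By (i) this set has measure at most $D$. Therefore $\sum_ir_i\le4D$, and the outer measure of $E$ is at most $12D+40\sum_ir_i\le172D$.
\end{proof}

\subsection{Uniqueness for most parameters}
In both applications $Q$ is a subset of space-time, and a limit solution $u$ is identified with the pair $(\{u>0\}\cap Q,\ \{u\ge0\}\cap Q)$.

\begin{thm}\label{thm:levels}
Let $\Omega_0\subset B_{R_0}$ be open and nonempty, and let $g_a:=\max\{-1,\min\{1,d_0+a\}\}$. Then
\[
|\{a\in[0,1]:\cD_T(g_a,0)>0\}|\le400\,LTe^{\Lambda T}|B_{R_0+1+\Lambda T}|.
\]
\end{thm}

\begin{proof}
Take $Q=\R^n\times(0,T)$, $d\mu=2Le^{\Lambda T}dx\,dt$ and $S_a=\cS_T(g_a,0)$. By \eqref{support}, condition (i) of Lemma~\ref{lem:cover} holds with $D=2LTe^{\Lambda T}|B_{R_0+1+\Lambda T}|$.

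Let $u\in S_a$, $\tu\in S_b$ and $r:=d(u,\tu)<b-a$. Then $K_0(u)+\overline B_r\subset\Omega_0(\tu)$, and the radius \eqref{rho} with $\ell=2L|N_t(u,\tu)|$ is nonnegative on $[0,T]$. So Lemma~\ref{lem:comp}(b) gives condition (ii).
\end{proof}

\begin{prop}\label{prop:most}
In the setting of Section~\ref{sec:family},
\[
|\{a\in I:\sigma(w^a)<\tau+\theta\}|\le C\,\frac{\theta^{1+\kappa}}{h(\tau+\theta)}.
\]
\end{prop}

\begin{proof}
Take $Q=\R^n\times(\tau,\tau+\theta)$, $d\mu=2Le^\Lambda h(t)^{-1}dx\,dt$ and $S_a=\cS_{\tau+\theta}(w^a)$. By \eqref{Nbound} and $p<1+\kappa$, condition (i) of Lemma~\ref{lem:cover} holds with $D=C\theta^{1+\kappa-p}/h_0$. Condition (ii) is the second part of Proposition~\ref{prop:order}.

If $\sigma(w^a)<\tau+\theta$, then $\cD_{\tau+\theta}(w^a)>0$. The interval $[0,\tau]$ contributes nothing to this quantity, by \eqref{fam2}. Hence $a$ belongs to the set $E$ of the lemma.
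\end{proof}

\section{Global Well-posedness}\label{sec:wp}

\subsection{Random forcing}
Let $W$ be the canonical Brownian motion, and let $(\cF_t)$ be its completed filtration. We use two classical facts: this filtration is right-continuous, and each of its martingales has a continuous version \cite[Chapters III and V]{RY}.

Fix $\e>0$ and $w_0\in\cP\cap C^1$. Let $\beta\in(\frac12,1)$ in the regular case and $\beta\in[0,\frac12)$ in the rough case, so that
\[
0\le\beta-\kappa<\tfrac12.
\]
We consider the random path
\begin{equation}\label{noise}
w:=w_0+\cI W,\qquad \cI W(t):=\e\int_0^t(t-s)^\beta\,dW_s.
\end{equation}
The operator $\cI$ is a linear map on $\cP$. Indeed $\cI W=\e W$ if $\beta=0$, and $\cI W(t)=\e\beta\int_0^t(t-s)^{\beta-1}W_s\,ds$ otherwise. If $\beta>\frac12$, then $\cI W$ is almost surely $C^1$, with derivative $\e\beta\int_0^t(t-s)^{\beta-1}dW_s$. After renaming $\e$, cases (a) and (b) of Theorem~\ref{T2} correspond to $\beta=\alpha+\frac12$ and $\beta=0$.

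By Lemma~\ref{lem:D}, $\{\sigma(w)<t\}=\{\cD_t(w)>0\}\in\cF_t$. Thus $\sigma:=\sigma(w)$ is a stopping time.

\begin{lem}\label{lem:cond}
Fix $T,R>0$, and let $G:=\{\|w\|_{T+1}\le R\}$. There is a function $\omega$ with $\omega(0+)=0$ such that, for all $\theta\in(0,1]$ and $\tau\in(0,T]$,
\[
\PP(G\cap\{\sigma<\theta\})\le\omega(\theta),\qquad
\PP(G\cap\{\sigma<\tau+\theta\}\mid\cF_\tau)\le\omega(\theta)\ \text{ a.s.\ on }\{\sigma>\tau\}.
\]
\end{lem}

\begin{proof}
We prove both bounds together, the first being the case $\tau=0$. If $\tau>0$, let $A$ be an event determined by $W|_{[0,\tau]}$ that agrees with $\{\sigma>\tau\}$ up to a null set. If $\tau=0$, let $A$ be the whole space.

\medskip

1. Fix $\gamma\in(\beta-\kappa,\frac12)$ and put $p:=\beta+1-\gamma$. Then $2\kappa<p<1+\kappa$. Define $k\in\cP$ by
\[
k'(s):=\sqrt{1-2\gamma}\;\theta^{\gamma-1/2}(s-\tau)^{-\gamma}\,\one_{(\tau,\tau+\theta)}(s).
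\]
Since $\|k'\|_{L^2}=1$, the variable $\xi:=\int k'\,dW$ is a standard Gaussian, independent of $W^\perp:=W-\xi k$. Also $W^\perp=W$ on $[0,\tau]$. On $[0,\tau+\theta]$ we have
\[
h(t):=\cI k(t)=c_1\theta^{\gamma-1/2}(t-\tau)_+^p,\qquad c_1=c_1(\e,\beta,\gamma)>0.
\]
In particular
\[
h(\tau+\theta)=c_1\theta^{\beta+1/2},\qquad \|h\|_{\tau+\theta}\le C\theta^\nu\ \text{ with }\ \nu:=\beta+\tfrac12-2\kappa>0.
\]

2. We condition on $W^\perp$. Set $w^a:=w_0+\cI W^\perp+ah$, so that $w=w^\xi$, and let $I:=[-\theta^{-\nu},\theta^{-\nu}]$. By Fubini's theorem, \eqref{fam2} holds for almost every $W^\perp$ in $A$. Fix such a $W^\perp$.

If $\|w^a\|_{T+1}>R$ for all $a\in I$, then $G$ can occur only when $\xi\notin I$. Otherwise $\|w^a\|_{\tau+\theta}\le R+2C$ for all $a\in I$. Then \eqref{fam1} holds with $R+2C$ in place of $R$, and Proposition~\ref{prop:most} applies. The density of $\xi$ is less than $1$. In either case, therefore,
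\[
\PP(G\cap\{\sigma<\tau+\theta\}\mid W^\perp)\le\PP(|\xi|>\theta^{-\nu})+C\theta^{\kappa+1/2-\beta}=:\omega(\theta)\quad\text{a.s.\ on }A.
\]
Both terms tend to zero with $\theta$. It remains to take the conditional expectation with respect to $\cF_\tau$.
\end{proof}

\begin{thm}\label{thm:as}
For the path \eqref{noise}, $\sigma=\infty$ almost surely. In particular \eqref{main} is almost surely globally well-posed.
\end{thm}

\begin{proof}
Fix $T$ and $R$, and let $G$ and $\omega$ be as in Lemma~\ref{lem:cond}. The first bound of that lemma gives $\PP(G\cap\{\sigma=0\})=0$.

Given $\theta\in(0,1]$, divide $(0,T]$ into intervals $(t_j,t_{j+1}]$ of length less than $\theta$. Let $E_j:=\{t_j<\sigma\le t_{j+1}\}$, and let $M^j$ be the continuous version of the martingale
\[
M^j_t:=\PP(G\cap E_j\mid\cF_t).
\]
For rational $t\in(t_j,t_{j+1})$ we have $E_j\subset\{\sigma<t+\theta\}$. Hence $M^j_t\le\omega(\theta)$ almost surely on $\{\sigma>t\}$. On $E_j$ we let $t\uparrow\sigma$ along the rationals, and continuity gives $M^j_\sigma\le\omega(\theta)$. Since $E_j\in\cF_{\sigma\wedge T}$, optional stopping yields
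\[
\PP(G\cap E_j)=\mathbb E\big[M^j_{\sigma\wedge T}\one_{E_j}\big]\le\omega(\theta)\,\PP(E_j).
\]
Summing over $j$ gives $\PP(G\cap\{0<\sigma\le T\})\le\omega(\theta)$. We let $\theta\to0$, then $R\to\infty$, and finally $T\to\infty$. The last assertion follows from Lemma~\ref{lem:D}.
\end{proof}

\subsection{Generic forcing}

\begin{thm}\label{thm:generic}
Let $\Omega_0$ satisfy Assumption~\ref{hypB}. The set of $f\in C([0,\infty))$ such that $\sigma(\int_0^\cdot f)=\infty$ is a dense $G_\delta$ for locally uniform convergence. For such $f$ the solution $u$ satisfies $|\Gamma_t(u)|=0$ for every $t$, and $t\mapsto\one_{\Omega_t(u)}$ is locally $\frac12$-H\"older continuous in $L^1$. In particular $u$ is a viscosity solution of \eqref{level} in the usual sense, with the continuous forcing $c=\lambda[\Omega_t(u)]$.
\end{thm}

\begin{proof}
The set in question is $\bigcap_{j\ge1}\{f:\cD_j(\int_0^\cdot f)<1/j\}$, which is a $G_\delta$ by Lemma~\ref{lem:D}. Given $f_0$, apply Theorem~\ref{thm:as} with $w_0=\int_0^\cdot f_0$, $\beta=\frac34$ and $\e=1/j$ for $j\ge1$. Almost every Brownian path then gives a sequence in this set that converges locally uniformly to $f_0$. The remaining statements follow from Lemma~\ref{lem:holder}.
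\end{proof}

\begin{rem}
The set of good $f$ depends on $\Omega_0$. However, a generic $f$, or almost every path \eqref{noise}, is good for all members of a given countable dense family of smooth domains. As $\cD_T$ is also upper semicontinuous in $g$, such a forcing makes \eqref{main} globally well-posed for a dense $G_\delta$ set of smooth initial domains.
\end{rem}

We finish with the equation of \cite{KK}, now without any condition on the shape of $\Omega_0$. Weak solutions are defined as before. We require in addition that, on each compact time interval, $\int\chi(t)\,dx$ stay in a compact subset of the domain of $\lambda_0$.

\begin{cor}\label{cor:volume}
Let $\lambda_0:(0,\infty)\to\R$ be locally Lipschitz with $\limsup_{v\to\infty}v^{-1/n}\lambda_0(v)<\infty$, and let $\Omega_0$ satisfy Assumption~\ref{hypB}. For a residual set of $f\in C([0,\infty))$, and almost surely for $f$ as in Theorem~\ref{T2}(a), the flow
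\[
V=-H+\lambda_0(|\Omega_t|)+f(t)
\]
has a unique maximal weak solution, defined on an interval $[0,T^*)$. Either $T^*=\infty$ or $\liminf_{t\uparrow T^*}|\Omega_t|=0$. If $\lambda_0$ is defined and locally Lipschitz on $[0,\infty)$, then $T^*=\infty$.
\end{cor}

\begin{proof}
The truncations $\lambda_j(v):=\lambda_0(\max\{1/j,\min\{j,v\}\})$ satisfy Assumption~\ref{hypA}. Take $f$ for which all the truncated problems are globally well-posed, and let $u_j$ be their solutions. The volume $|\Omega_t(u_j)|$ is continuous in $t$. For large $j$, let $T_j>0$ be the first time at which it leaves $(1/j,j)$.

By uniqueness, $u_{j+1}=u_j$ on $[0,T_j]$. So the $u_j$ define a solution on $[0,T^*)$, where $T^*:=\sup_jT_j$. Any weak solution on a compact interval solves the $j$-th problem for large $j$, and is therefore a restriction of this one.

Suppose that $T^*<\infty$ and that the volume stays away from zero. Then $\lambda_0(|\Omega_t|)\le C(1+|\Omega_t|^{1/n})$ on $[0,T^*)$. Comparison with planar fronts shows that $\Omega_t$ lies in the ball of radius
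\[
R_0+\int_0^t\big(\lambda_0(|\Omega_s|)+f(s)\big)\,ds.
\]
By Gronwall's inequality the volume is bounded on $[0,T^*)$. This contradicts the definition of $T_j$ for large $j$. For the last assertion, use the truncations $\lambda_0(\min\{j,v\})$ instead.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:holder}}

We use the parabolic regularization and energy estimate of Evans and Spruck \cite{ES1,ES4}. Let $M:=\Lambda+R$. Let $v_0$ be Lipschitz with compact support, let $c\in\cA$, and put $v:=U[c,w]v_0$. We claim that
\begin{equation}\label{L1}
\|v(t)-v(s)\|_{L^1}\le\sqrt2\,e^{M^2T/2}\,|t-s|^{1/2}\int|Dv_0|\,dx\qquad\text{for }s,t\in[0,T].
\end{equation}

By \eqref{cont} and mollification, we may assume that $v_0$ and $F:=c+w'$ are smooth, with $|F|\le M$. The function $v$ vanishes outside a fixed ball. We may therefore modify $F$ outside a larger ball and work on a large flat torus.

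For $\eta>0$ write $|q|_\eta:=(\eta^2+|q|^2)^{1/2}$, and consider
\[
v^\eta_t=|Dv^\eta|_\eta\Big(\Div\frac{Dv^\eta}{|Dv^\eta|_\eta}+F\Big),\qquad v^\eta(0)=v_0.
\]
The maximum principle bounds $Dv^\eta$ on $[0,T]$, uniformly for $\eta\le1$. Hence this equation has a smooth solution. By stability and comparison for viscosity solutions, $v^\eta\to v$ uniformly as $\eta\to0$. Integration by parts gives
\[
\frac d{dt}\int|Dv^\eta|_\eta=-\int\frac{(v_t^\eta)^2}{|Dv^\eta|_\eta}+\int Fv^\eta_t
\le-\frac12\int\frac{(v_t^\eta)^2}{|Dv^\eta|_\eta}+\frac{M^2}2\int|Dv^\eta|_\eta.
\]
By Gronwall's inequality, for $t\le T$,
\[
\int|Dv^\eta(t)|_\eta+\frac12\int_0^t\!\!\int\frac{(v^\eta_t)^2}{|Dv^\eta|_\eta}\le e^{M^2T/2}\int|Dv_0|_\eta.
\]
We estimate $\int_s^t\!\int|v^\eta_t|$ by the Cauchy--Schwarz inequality and let $\eta\to0$. This proves \eqref{L1}.

Now let $u\in\cS_T(w)$. For $j\ge2$ set
\[
\phi_j^-(z):=\min\{1,(jz)_+\},\qquad\phi_j^+(z):=\min\{1,(1+jz)_+\}.
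\]
Since $\partial\Omega_0$ is Lipschitz,
\[
\int|D(\phi_j^\pm\circ g_0)|\,dx\le j\,|\{|d_0|\le1/j\}|\le C(\Omega_0).
\]
Apply \eqref{L1} to $\phi_j^\pm\circ U[c_k,w]g_0$, where $c_k$ are approximating fields for $u$, and let $k\to\infty$. We obtain
\[
\|\phi^\pm_j\circ u(t)-\phi^\pm_j\circ u(s)\|_{L^1}\le C|t-s|^{1/2}.
\]
As $j\to\infty$, $\phi_j^-\circ u(t)$ increases to $\one_{\Omega_t(u)}$ and $\phi_j^+\circ u(t)$ decreases to $\one_{K_t(u)}$. The lemma follows.\hfill$\Box$

\end{document}
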